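\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\newtheorem*{redthm}{Theorem \ref{thm:reduction}}
\newcommand{\bw}{\mathsf{bw}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}

\title{Hardness of poly(OPT)-approximation for bandwidth, even on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of approximating the bandwidth of an $n$-vertex graph within a factor that depends only on the optimum $k$. Dregi and Lokshtanov (ICALP 2014) achieved ratio $k^{\cO(k)}$ on trees. They asked whether a ratio polynomial in $k$ is possible, either in polynomial time or in fixed-parameter tractable (FPT) time. We answer both questions negatively, assuming the Exponential Time Hypothesis. Already on trees of maximum degree three, and for every function $F$,
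\begin{itemize}
\item no algorithm with running time $F(k)\cdot n^{\cO(1)}$ has ratio $2^{o(\sqrt{k})}$;
\item no algorithm with running time $F(k)\cdot n^{o(k/\log^2k)}$ has ratio $k^{\cO(1)}$;
\item no algorithm with running time $F(k)\cdot n^{o(k)}$ has constant ratio.
\end{itemize}
Thus the best ratio attainable on trees in FPT time is $\exp(k^{\Theta(1)})$, and the exponent of Saxe's exact algorithm is nearly optimal even for very coarse approximation.
\end{abstract}

\section{Introduction}

Placing the vertices of a graph on a line so that every edge is short is a basic task in sparse matrix computation and in the theory of metric embeddings. It has two standard formulations. In the \emph{minimum distortion} problem, the images of two vertices must be at least as far apart as the vertices are in the graph. In the \emph{bandwidth} problem, the images only need to be distinct integers. In both cases one minimizes the length of the longest edge.

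When the optimum is small, the first problem is well understood. Carpenter, Fomin, Lokshtanov, Saurabh and Sidiropoulos \cite{CFLSS} showed that an embedding of distortion $\mathrm{poly}(\mathsf{OPT})$ can be computed in polynomial time, and an optimal one in FPT time, even if the line is replaced by any fixed $1$-dimensional complex.

The known guarantees for bandwidth are much weaker. Given a tree of bandwidth $k$, the polynomial-time algorithm of Dregi and Lokshtanov \cite{DL} finds a layout of bandwidth $k^{\cO(k)}$. For general graphs, the recent FPT algorithm of Chudnovsky, Lokshtanov and Nevo \cite{CLN} has a doubly exponential guarantee. Dregi and Lokshtanov asked whether trees admit an approximation ratio polynomial in $k$, and whether it helps to allow FPT time. We show that, under the Exponential Time Hypothesis (ETH), the answer to both questions is no.

\subsection{Our contribution}

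Our main result is a trade-off between the approximation ratio and the exponent of the running time. It holds separately for every fixed value of $k$, and is proved in Section~\ref{sec:final}.

\begin{mainthm}
Assume ETH. There is a constant $\delta>0$ such that the following holds for every integer $k\ge1$ and all reals $\alpha\ge2$ and $\gamma\ge1$. If an algorithm with running time $\cO(n^\gamma)$ distinguishes $\bw(T)\le k$ from $\bw(T)>\alpha k$ for $n$-vertex trees $T$ of maximum degree at most $3$, then $\gamma\cdot\log^2\alpha\ge\delta k$.
\end{mainthm}

A factor $F(k)$ in the running time is a constant once $k$ is fixed. Applying the theorem to one sufficiently large $k$ therefore gives the following.

\begin{corollary}\label{cor:main}
Assume ETH, and let $F$ be any function. On trees of maximum degree at most $3$, bandwidth has
\begin{enumerate}
\item no $2^{o(\sqrt k)}$-approximation in time $F(k)\cdot n^{\cO(1)}$,
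\item no $k^{\cO(1)}$-approximation in time $F(k)\cdot n^{o(k/\log^2k)}$, and
\item no $\cO(1)$-approximation in time $F(k)\cdot n^{o(k)}$.
\end{enumerate}
\end{corollary}

Together with \cite{DL}, this places the best FPT ratio for trees between $2^{\Omega(\sqrt k)}$ and $2^{\cO(k\log k)}$. We do not determine the exact power of $k$ in the exponent.

The theorem follows from an unconditional reduction, presented in Section~\ref{sec:reduction}. Its upper bound on the bandwidth is linear in a parameter $t$, and its lower bound is exponential in $t$. No PCP theorem is used.

\begin{redthm}
There is an absolute constant $c_0\ge1$ such that the following holds for all fixed integers $K\ge2$ and $t\ge1$. From a $3$-CNF formula $\varphi$ with $m$ clauses one can construct a tree $T$ of maximum degree at most $3$ with $n\le2^{63tm/K+\cO(\sqrt m)}$ vertices, in time $\cO(n^{c_0})$, such that $\bw(T)\le4tK$ if $\varphi$ is satisfiable, and $\bw(T)\ge2^{t-1}K$ otherwise. The hidden constants depend only on $K$ and $t$.
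\end{redthm}

\subsection{Related work}

\paragraph{Exact algorithms.}
Bandwidth is NP-hard on very restricted trees \cite{Monien}. Saxe \cite{Saxe} showed how to decide whether it is at most $k$ in time $2^{\cO(k)}n^{k+1}$. The problem is hard for every level of the W-hierarchy \cite{BFH,Bod}, and ETH excludes running time $F(k)n^{o(k)}$ even on trees \cite{DL}. The third part of Corollary~\ref{cor:main} extends this last bound for trees from exact algorithms to every constant ratio.

\paragraph{Approximation in terms of $n$.}
Feige \cite{Feige} obtained a ratio polylogarithmic in $n$, which was improved by Dunagan and Vempala \cite{DV}. Dubey, Feige and Unger \cite{DFU} proved that every constant ratio is NP-hard, even on caterpillars. They also excluded a ratio of order $\sqrt{\log n/\log\log n}$, unless NP has quasi-polynomial algorithms. These hardness results concern polynomial time, and they do not exclude a ratio polynomial in $k$. Indeed, on caterpillars a layout of bandwidth $\cO(k^3)$ can be found in polynomial time \cite{DL}.

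\paragraph{Approximation in terms of $k$.}
The works closest to ours are \cite{DL} and \cite{CLN}. The algorithm of \cite{CLN} runs in time $2^{\cO(9^k)}n^{\cO(1)}$, and returns either a subtree of bandwidth at least $k$ or a layout of bandwidth at most $(10^{85}k^{28})^{4^k}$. This answered a question of Chung and Seymour \cite{CS}. We are not aware of an earlier result that excludes an FPT algorithm with a large constant ratio, even on general graphs.

\paragraph{Low-distortion embeddings.}
For embedding unweighted graphs into the line, distortion $\cO(\mathsf{OPT}^2)$ is achievable in polynomial time \cite{BDGRRRS}, and the exact problem is FPT \cite{FFLLRS}. The results of \cite{CFLSS} give both kinds of algorithm for subdivisions of a fixed graph. By Corollary~\ref{cor:main}, once non-contraction is weakened to injectivity, ETH forbids a $\mathrm{poly}(\mathsf{OPT})$ guarantee even in FPT time.

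\section{Notation and definitions}

We write $[K]=\{1,\dots,K\}$, and logarithms are to base $2$. The length of a path is its number of edges, and $|I|$ is the length of a real interval $I$.

A \emph{layout} of a graph $G$ is an injection $f:V(G)\to\Z$. Its \emph{bandwidth} is the maximum of $|f(u)-f(v)|$ over all edges $uv$, and $\bw(G)$ is the least bandwidth of a layout of $G$. An \emph{$\alpha(k)$-approximation} receives $G$ and $k$, and either correctly reports that $\bw(G)>k$ or returns a layout of bandwidth at most $\alpha(k)\cdot k$. In particular, it distinguishes $\bw(G)\le k$ from $\bw(G)>\alpha(k)\cdot k$.

We view a tree as a $1$-dimensional complex with edges of unit length, and we extend maps from the vertices to the edges linearly. The image $f(P)$ of a path $P$ is then a closed interval.

ETH \cite{IP} is used in the following form, which is a consequence of the Sparsification Lemma.

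\begin{theorem}[Impagliazzo, Paturi and Zane \cite{IPZ}]\label{thm:eth}
If ETH holds, then there is an $\varepsilon>0$ such that satisfiability of $3$-CNF formulas with $m$ clauses cannot be decided in time $\cO(2^{\varepsilon m})$.
\end{theorem}

\section{Overview of our results and techniques}

\paragraph{Interesting points and boring windows.}
Our analysis of layouts resembles an idea behind the algorithms of Carpenter et al.\ \cite{CFLSS}. They separate an embedding into \emph{interesting} places, whose extent is bounded by a local density argument, and \emph{boring} parts, which behave like pieces of a line. They do this at one scale, in order to limit what an algorithm has to guess. We do it at many scales, in order to analyze an arbitrary layout.

Consider edge-disjoint paths of length $\ell$ in a layout of bandwidth $B$, and call the endpoints of their images interesting. By local density, an interval of length $\ell/2$ contains only $\cO(B)$ interesting points. It therefore contains a boring window of length $\Omega(\ell/B)$, which each path either crosses completely or does not enter. We repeat this inside the window, with shorter paths. This lets us follow many paths at once, however the layout folds them.

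\paragraph{One copy or two.}
The tree is built from groups of $K$ long paths, which are forced to run side by side somewhere in every layout. Each path is labelled periodically by the elements of $\Z_Q$, so a small window sees a tuple in $\Z_Q^K$. A layout can influence this tuple by shifting the paths against each other. Smaller groups are attached to the paths at rare positions that depend on the labels.

If the formula is satisfiable, there are shifts under which the smaller groups never overlap. Each level of the recursion then adds $\cO(K)$ to the bandwidth. If the formula is unsatisfiable, every tuple fails some test, and the failure allows us to find a window crossed by two smaller groups.

\paragraph{Doubling all groups.}
For an exponential gap, all groups of a level must double within one common window. We give each group its own range of scales for this purpose, so that work on one group does not affect the others.

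Scales are expensive, since each one multiplies the size of the tree. Two devices keep the size under control. First, all groups of a level read their labels at the same scale, so the factor $Q=2^{\cO(m/K)}$ is paid only $t$ times. Second, a test is identified by a pair of scales, so $\cO(\sqrt m)$ scales suffice for $\cO(m)$ tests.

\paragraph{Ideas from other work.}
Exact hardness proofs for bandwidth already encode choices by the offsets of parallel paths \cite{DL,Bod}. Recursively defined trees of large bandwidth appear in \cite{CS,DL}, and a recursive gap amplification appears in \cite{DFU}. Serving many requirements in turn along one nested sequence of intervals is in the spirit of Schmidt's games \cite{Schmidt}.

\section{Preliminaries on layouts}

Our upper bound uses the standard passage from buckets to layouts; see e.g.\ \cite{FT}.

\begin{lemma}\label{lem:bucket}
Let $g:V(G)\to\Z$ satisfy $|g(u)-g(v)|\le1$ for every edge $uv$, and suppose that $g$ takes each value at most $w$ times. Then $\bw(G)\le2w$.
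\end{lemma}
\begin{proof}
Number the vertices in non-decreasing order of $g$. The ends of an edge, and all vertices between them, use at most two values of $g$.
\end{proof}

The next lemma plays the role that the local density lemma plays in \cite{CFLSS}.

\begin{lemma}[Local Density]\label{lem:density}
Let $B$ and $\ell$ be positive integers, and let $f$ be a layout of a tree with bandwidth at most $B$.
\begin{enumerate}
\item[(a)] Every path $P$ of length $\ell$ satisfies $\ell\le|f(P)|\le B\ell$.
\item[(b)] If the images of $N$ edge-disjoint paths of length $\ell$ meet an interval $I$, then $N\le|I|/\ell+2B$.
\item[(c)] If the images of $N$ vertex-disjoint paths contain a common interval of positive length, then $N\le B$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The $\ell+1$ vertices of $P$ go to distinct integers, and each edge has an image of length at most $B$.

(b) Assume $N\ge1$. The union of the paths is a forest with $N\ell$ edges, so it has at least $N\ell+1$ vertices. By (a), these go to distinct integers in an interval of length $|I|+2B\ell$. Hence $N\ell\le|I|+2B\ell$.

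(c) Choose a non-integer $y$ in the common interval. Each path has an edge $uv$ with $f(u)<y<f(v)$. The $N$ values $f(u)$ are distinct integers in $(y-B,y)$, and this interval contains exactly $B$ integers.
\end{proof}

\begin{lemma}[Boring Window]\label{lem:boring}
Let $f$, $B$ and $\ell$ be as in Lemma~\ref{lem:density}. Let $\mathcal P$ be a family of edge-disjoint paths of length $\ell$, and let $I$ be a closed interval of length $\ell/2$. There is a closed interval $W\subseteq I$ of length $\ell/(10B)$ such that, for every $P\in\mathcal P$, if $f(P)$ contains the midpoint of $W$, then $f(P)\supseteq W$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:density}(b), at most $2B$ paths of $\mathcal P$ have an image that meets $I$. The endpoints of these images cut $I$ into at most $4B+1\le5B$ intervals. Choose $W$ inside a longest one. No image has an endpoint in the interior of $W$, and the claim follows.
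\end{proof}

\section{A shift-invariant form of satisfiability}

Shifting the paths of a group controls only the differences between their labels. We therefore need a constraint system with a solution that survives the addition of a common constant.

\begin{definition}
A \emph{test} on $\Z_Q^K$ is a quadruple $(i,j,A,A')$, where $i,j\in[K]$ are distinct and $A,A'\subseteq\Z_Q$. A tuple $(x_1,\dots,x_K)$ \emph{fails} the test if $x_i\in A$ and $x_j\in A'$. Given a list of tests, a tuple is \emph{good} if it fails none of them.
\end{definition}

\begin{lemma}\label{lem:shift}
Let $K\ge2$, and let $\varphi$ be a $3$-CNF formula with $m\ge1$ clauses. Put $L=12\lceil m/(K-1)\rceil$ and $Q=6^L$. There is a list of at most $6^{13}m$ tests on $\Z_Q^K$ with the following properties.
\begin{enumerate}
\item[(a)] If $\varphi$ is satisfiable, then there are $s_1,\dots,s_K$ such that $(z+s_1,\dots,z+s_K)$ is good for every $z\in\Z_Q$.
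\item[(b)] If $\varphi$ is unsatisfiable, then no tuple is good.
\end{enumerate}
Each set in a test is described by prescribing at most six base-$6$ digits, and these descriptions can be computed in polynomial time.
\end{lemma}
\begin{proof}
Distribute the clauses among \emph{rows} $1,\dots,K-1$, with at most $L/12$ clauses in each row. For each variable, list the clauses that contain it, and join every two consecutive clauses of the list by a \emph{link} belonging to this variable. There are at most $3m$ links, and each clause is an end of at most six. A link \emph{touches} the rows of its ends, so each row is touched by at most $L/2$ links. Greedily give each link $e$ a position $p(e)\in\{0,\dots,L-1\}$, so that links touching a common row have different positions.

Write $x[p]$ for the $p$th base-$6$ digit of $x\in\Z_Q$. For a tuple $(x_1,\dots,x_K)$, put
\[
\Delta_i[p]=(x_i[p]-x_K[p])\bmod6.
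\]
We say that the residues $0$ and $1$ \emph{encode} false, and that $3$ and $4$ encode true. We impose two kinds of constraint.
\begin{itemize}
\item For a clause $C$ in row $i$: there is an assignment $\tau_C$ to the variables of $C$ that satisfies $C$, such that for every link $e$ with an end at $C$, the residue $\Delta_i[p(e)]$ encodes the value that $\tau_C$ gives to the variable of $e$.
\item For a link $e$ touching two different rows $i$ and $j$: the difference $x_i[p(e)]-x_j[p(e)]$ is congruent to $-1$, $0$ or $1$ modulo $6$.
\end{itemize}
There are at most $4m$ constraints. Each involves two coordinates of the tuple, and at most six digits of each. We create one test for every setting of these digits that violates the constraint. This gives at most $4m\cdot6^{12}$ tests, and a tuple is good exactly when it satisfies all constraints.

For (a), fix a satisfying assignment. Let $s_K=0$. For a row $i$, let $s_i[p]=3$ if some link with position $p$ touches row $i$ and belongs to a true variable, and let $s_i[p]=0$ otherwise. Put $x_i=z+s_i$. Every carry in this addition is $0$ or $1$, so $\Delta_i[p]\in\{s_i[p],s_i[p]+1\}$. Hence the clause constraints hold. If a link with position $p$ touches rows $i$ and $j$, then $s_i[p]=s_j[p]$. Its constraint holds because $x_i[p]-x_j[p]\equiv\Delta_i[p]-\Delta_j[p]\pmod 6$.

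For (b), suppose that some tuple is good, and choose assignments $\tau_C$ as in the clause constraints. Consider a link with position $p$ whose ends $C$ and $C'$ lie in rows $i$ and $j$. If $\tau_C$ and $\tau_{C'}$ disagreed on its variable, then $\Delta_i[p]-\Delta_j[p]$ would be congruent to $2$, $3$ or $4$. This is impossible for $i=j$, and it violates the link constraint for $i\ne j$. The links of a variable connect all clauses containing it. Thus the assignments $\tau_C$ are consistent, and together they satisfy $\varphi$.
\end{proof}

\section{A gap reduction to the bandwidth of trees}\label{sec:reduction}

Fix $K\ge2$, $t\ge1$ and a formula $\varphi$ with $m\ge1$ clauses. Take $Q$ and the tests from Lemma~\ref{lem:shift}. We use three further parameters:
\begin{itemize}
\item $B=2^{t-1}K$ (the bandwidth that an unsatisfiable formula will force),
\item $M=40B^2$ (the separation between scales),
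\item $R=\lceil\sqrt{6^{13}m}\,\rceil$ (the number of addresses).
\end{itemize}
Pad the list with copies of $(1,2,\emptyset,\emptyset)$ until it has $R^2$ tests, and index the tests by the pairs $(a,b)\in[R]^2$.

\subsection{The BUILD algorithm}

\paragraph{Rounds.}
The tree is built in rounds, one for each scale, from large scales to small. The rounds are grouped into \emph{stages} $d=0,\dots,t-1$. Stage $d$ consists of the following rounds, in this order.
\begin{enumerate}
\item For each word $\sigma\in\{0,1\}^d$ in turn, the \emph{growth rounds} $(\sigma,2),\dots,(\sigma,K)$.
\item One \emph{value round}.
\item If $d<t-1$, then for each $\sigma\in\{0,1\}^d$ in turn, the \emph{trial of $\sigma$}. It consists of $R$ \emph{address rounds}, then $R$ \emph{test rounds}, and then $K$ \emph{final rounds}.
\end{enumerate}
Number all rounds $1,\dots,\Lambda$, and let $\nu_d$ be the number of the value round of stage $d$. Let $q_\rho=Q$ if $\rho$ is a value round, and $q_\rho=M$ otherwise. Define
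\[
\ell_\Lambda=2,\qquad \ell_{\rho-1}=Mq_\rho\ell_\rho\quad(1\le\rho\le\Lambda),\qquad \pi_d=Q\ell_{\nu_d}.
\]

\paragraph{Strands.}
The tree is a union of paths called \emph{strands}. A strand $S$ has a \emph{type} $(\sigma,i)$ with $\sigma\in\{0,1\}^d$ and $i\in[K]$. We call $d$ its \emph{depth} and $i$ its \emph{index}. It is \emph{born} in some round $\rho_0<\nu_d$, and we put $\lambda(S)=\ell_{\rho_0}$.

The strand consists of a \emph{stem} of length $2\pi_d$, followed by a \emph{body} of length $\lambda(S)/2$. The first vertex of the stem is its \emph{anchor}. The anchor exists before $S$ is born, and all other vertices of $S$ are new. Since $\lambda(S)\ge\ell_{\nu_d-1}=M\pi_d$, the length of $S$ is less than $\lambda(S)$. Distinct strands have vertex-disjoint bodies.

\paragraph{Blocks.}
Identify the body of $S$ with $[0,\lambda(S)/2]$, where $0$ is the end of the stem. For $\rho>\rho_0$, the \emph{$\rho$-blocks} of $S$ are the subpaths $[r\ell_\rho,(r+1)\ell_\rho]$ of the body, for integers $r$. The \emph{digit} of such a block is $r\bmod q_\rho$. The \emph{$\rho$-periods} are the subpaths $[rq_\rho\ell_\rho,(r+1)q_\rho\ell_\rho]$. By convention, the whole body is the only $\rho_0$-block of $S$. As $M$ is even, every $(\rho-1)$-block is a union of $\rho$-periods.

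\begin{definition}
Let $S$ be a strand of type $(\sigma,i)$ and depth $d$, born before round $\rho$. Let $Y$ be a $\rho$-block of $S$.
\begin{enumerate}
\item $Y$ is \emph{marked} if $\rho$ is not a value round and the digit of $Y$ is $1$.
\item If $\rho\ge\nu_d$, the \emph{value} of $Y$ is the digit of the $\nu_d$-block containing $Y$. It is an element of $\Z_Q$.
\item If $\rho$ is a test round of the trial of $\sigma$, the \emph{address} of $Y$ is the least $a\in[R]$ such that $Y$ lies in a marked block of the $a$th address round of that trial. If there is no such $a$, then $Y$ has no address.
\end{enumerate}
\end{definition}

\paragraph{Description of the BUILD algorithm.}
Start with a root vertex and one strand anchored at it. This strand is born in round $0$, and has depth $0$ and index $1$.

To \emph{attach} a strand to a $\rho$-block $Y$ means to create a strand born in round $\rho$ whose anchor is the first vertex of $Y$. We call $Y$ its \emph{base}, and the strand containing $Y$ its \emph{parent}. The rules below also \emph{close} certain blocks. Closing a block closes all blocks inside it, and a block that is not closed is \emph{open}.

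For $\rho=1,\dots,\Lambda$, consider each strand $S$ born before round $\rho$, say of type $(\sigma,h)$. For each marked $\rho$-block $Y$ of $S$ that lies in an open $(\rho-1)$-block, apply the relevant rule below. If no rule is relevant, do nothing.
\begin{description}
\item[Rule 1.] If $\rho$ is the growth round $(\sigma,h+1)$, attach a strand of type $(\sigma,h+1)$ to $Y$.
\item[Rule 2.] Suppose that $\rho$ is the $b$th test round of the trial of $\sigma$, and that $Y$ has an address $a$. Let $x$ be the value of $Y$, and let $(i,j,A,A')$ be the test indexed by $(a,b)$. If $h=i$ and $x\in A$, attach a strand of type $(\sigma0,1)$ to $Y$. If $h=j$ and $x\in A'$, leave $Y$ open. In every other case, including when a strand was attached, close $Y$.
\item[Rule 3.] Suppose that $\rho$ is the $j$th final round of the trial of $\sigma$. If $h=j$, attach a strand of type $(\sigma1,1)$ to $Y$. Whether or not $h=j$, close $Y$.
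\end{description}
Let $T$ be the resulting tree, and let $n=|V(T)|$.

\begin{lemma}\label{lem:size}
The tree $T$ has maximum degree at most $3$, and $n\le2^{63tm/K+\cO(\sqrt m)}$. It can be constructed in time $\cO(n^{c_0})$ for an absolute constant $c_0$. The hidden constants depend only on $K$ and $t$.
\end{lemma}
\begin{proof}
A body vertex $u$ becomes an anchor in round $\rho$ only if $u\equiv\ell_\rho\pmod{M\ell_\rho}$. A vertex of the same body that became an anchor in an earlier round is a multiple of $M\ell_\rho$. So each vertex anchors at most one strand, which gives the degree bound.

Consider the children of a strand $S$. Those created by Rule~1 have edge-disjoint bases. So do those created by Rules~2 and~3, since these rules close the base. The length of the base of a child $S'$ is $\lambda(S')$, and the body of $S$ has length $\lambda(S)/2$. Hence the sum of $\lambda(S')$ over all children is at most $\lambda(S)$.

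The pair (depth, index) increases lexicographically from parent to child, so there are at most $tK$ generations of strands. It follows that $n\le1+tK\ell_0$. We have $\ell_0\le2M^{2\Lambda}Q^t$ and $\Lambda=\cO(\sqrt m)$. Also,
\[
\log Q\le(24m/K+12)\log6\le63m/K+32.
\]
This gives the bound on $n$. Finally, $n\ge\ell_0/2\ge Q$, so $m=\cO(\log n)$. Each round examines at most $n$ blocks, and spends time polynomial in $m$ and $\log n$ on each.
\end{proof}

\subsection{Laying out the tree of a satisfiable formula}

\begin{lemma}\label{lem:yes}
If $\varphi$ is satisfiable, then $\bw(T)\le4tK$.
\end{lemma}
\begin{proof}
Take $s_1,\dots,s_K$ from Lemma~\ref{lem:shift}(a). We define $g:V(T)\to\Z$ strand by strand, starting with the value $0$ at the root. Let $S$ have depth $d$, index $i$ and anchor $w$. Let $o_S$ be the integer with
\[
g(w)+\pi_d\le o_S<g(w)+2\pi_d
\qquad\text{and}\qquad
o_S\equiv-s_i\ell_{\nu_d}\pmod{\pi_d}.
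\]
Number the edges of the stem $1,\dots,2\pi_d$, starting at $w$. Let $g$ increase by $1$ along every odd edge and along $o_S-g(w)-\pi_d$ of the even edges. Let it be constant along the other even edges. On the body, put $g(u)=o_S+u$.

Then $g$ changes by at most $1$ along each edge, and it takes each value on at most two vertices of $S$. All vertices of $S$ other than $w$ are mapped into the open interval
\[
J_S=\bigl(g(w),\,g(w)+\lambda(S)\bigr).
\]
If $S$ has a base $Y$, then $J_S$ is the interior of $g(Y)$. Say that $S$ \emph{covers} an integer $y$ if $y\in J_S$. If a strand covers $y$, then so does its parent.

\medskip\noindent\emph{Claim.} For every integer $y$ and every pair $(d,i)$, at most one strand of depth $d$ and index $i$ covers $y$.
\medskip

No strand covers the image of the root. So the claim implies that $g$ takes each value at most $2tK$ times, and Lemma~\ref{lem:bucket} completes the proof.

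We prove the claim by lexicographic induction on $(d,i)$. There is only one strand with $(d,i)=(0,1)$. Let $i>1$. The parent of a strand in question has depth $d$ and index $i-1$, and covers $y$, so it is unique. Its children under Rule~1 have edge-disjoint bases, and $g$ is a translation on its body. Hence at most one of them covers $y$.

It remains to treat the pair $(d+1,1)$, assuming the claim for depth $d$. Suppose that two distinct strands of depth $d+1$ and index $1$ cover $y$. Let them be born in rounds $\rho\le\rho'$, with bases $Y$ and $Y'$, and with parents $U$ and $U'$. Both parents descend through Rule~1 from (or are equal to) the unique strand of depth $d$ and index $1$ that covers $y$. Their types are therefore $(\sigma,h)$ and $(\sigma,h')$ for the same word $\sigma$, and both $\rho$ and $\rho'$ belong to the trial of $\sigma$.

If $h=h'$, then $U=U'$ by induction. This is impossible, because the children of $U$ under Rules~2 and~3 have edge-disjoint bases. So $h\ne h'$. Let $Y''$ be the $\rho$-block of $U'$ that contains $Y'$.

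The point $y-o_U$ is interior to $Y$, and the point $y-o_{U'}$ is interior to $Y''$. Moreover,
\[
y-o_U\equiv y+s_h\ell_{\nu_d}
\qquad\text{and}\qquad
y-o_{U'}\equiv y+s_{h'}\ell_{\nu_d}\pmod{Q\ell_{\nu_d}}.
\]
Thus $Y$ and $Y''$ have values $z+s_h$ and $z+s_{h'}$, where $z=\lfloor y/\ell_{\nu_d}\rfloor \bmod Q$. For every round $\theta$ with $\nu_d<\theta\le\rho$, the number $q_\theta\ell_\theta$ divides $\ell_{\nu_d}$. So the $\theta$-blocks containing $Y$ and $Y''$ both have digit $\lfloor y/\ell_\theta\rfloor\bmod q_\theta$. In particular $Y''$ is marked, and if $\rho$ is a test round, then $Y''$ has the same address as $Y$.

The $(\rho-1)$-block containing $Y''$ is open, since otherwise nothing could be attached to $Y'$. Hence the rule that attached a strand to $Y$ is also applied to $Y''$.

If this is Rule~3, then $\rho$ is the $h$th final round. As $h'\ne h$, the rule closes $Y''$ and attaches nothing. If it is Rule~2, then both blocks use the same test $(h,j,A,A')$, and $z+s_h\in A$. The tuple $(z+s_1,\dots,z+s_K)$ is good, so $z+s_j\notin A'$. Again the rule closes $Y''$ and attaches nothing. In both cases $Y'\subseteq Y''$ cannot be a base, a contradiction.
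\end{proof}

\subsection{ZOOMing into an arbitrary layout}

In this subsection and the next, $f$ is a layout of $T$ with bandwidth at most $B$.

\begin{definition}
A \emph{$\rho$-snapshot} consists of a closed interval $W$ of length $\ell_\rho/(10B)$, a set $\mathcal S$ of strands born no later than round $\rho$, and a $\rho$-block $X_S$ of each $S\in\mathcal S$ with $f(X_S)\supseteq W$. We call $X_S$ the \emph{current block} of $S$.

A $\rho$-snapshot \emph{refines} a $(\rho-1)$-snapshot if it contains all strands of the latter, and the new current block of each such strand lies inside its old one.
\end{definition}

\begin{lemma}[Zoom Lemma]\label{lem:zoom}
For $1\le\rho\le\Lambda$, every $(\rho-1)$-snapshot $(W,\mathcal S,(X_S)_{S\in\mathcal S})$ has a refinement. If $\rho$ is not a value round, then the refinement can be chosen to satisfy any one of the following requirements.
\begin{description}
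\item[SKIP.] No strand of $\mathcal S$ has a marked current block.
\item[SELECT$(S)$.] A prescribed strand $S\in\mathcal S$ has a marked current block.
\item[SPAWN$(S)$.] The refinement contains a child of a prescribed strand $S\in\mathcal S$, born in round $\rho$. For this we assume that every marked $\rho$-block inside $X_S$ is a base.
\end{description}
\end{lemma}
\begin{proof}
Write $\ell=\ell_\rho$, and note that $|W|=Mq_\rho\ell/(10B)=4Bq_\rho\ell$. Let $\mathcal P$ consist of all $\rho$-blocks inside the blocks $X_S$, $S\in\mathcal S$. These are edge-disjoint paths of length $\ell$.

Every closed interval $I\subseteq W$ of length $\ell/2$ yields a refinement, as follows. Lemma~\ref{lem:boring} gives $W'\subseteq I$ of length $\ell/(10B)$. For each $S\in\mathcal S$, the midpoint of $W'$ lies in $f(X_S)$, and hence in the image of a $\rho$-block inside $X_S$. That image contains $W'$, so we can make this block current. This proves the first assertion. Now let $q_\rho=M$, so that $|W|=4BMℓ$ and each $\rho$-period contains exactly one marked $\rho$-block.

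For SKIP, apply Lemma~\ref{lem:density}(b) to the $\rho$-periods inside the blocks $X_S$. It shows that at most $|W|/(M\ell)+2B=6B$ marked blocks of $\mathcal P$ have an image that meets $W$. These images have total length at most $6B^2\ell$. Removing them from $W$ leaves at most $6B+1$ intervals, of total length at least $(160B^3-6B^2)\ell$. One of these is longer than $\ell$, and we choose $I$ inside it.

For the other two requirements, take a $\rho$-period inside $X_S$ whose image contains the midpoint of $W$. Let $Y$ be its marked $\rho$-block. By Lemma~\ref{lem:density}(a), all of $f(Y)$ is within distance $BM\ell$ of that midpoint. A strand with base $Y$ has length less than $\ell$, so its image is within distance $BM\ell+B\ell\le|W|/2$ of the midpoint. Both images therefore lie in $W$.

For SELECT$(S)$, use $|f(Y)|\ge\ell$ to choose $I\subseteq f(Y)$, and take $Y$ as the new current block of $S$. For SPAWN$(S)$, let $S'$ be the strand with base $Y$. Its body has length $\ell/2$, so by Lemma~\ref{lem:density}(a) we can choose $I$ inside the image of the body. Add $S'$ to the resulting snapshot, with its body as the current block.
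\end{proof}

\subsection{The tree of an unsatisfiable formula}

We first show that a trial turns one group of strands into the beginnings of two.

\begin{lemma}[Doubling Lemma]\label{lem:double}
Let $\varphi$ be unsatisfiable, and let $\sigma\in\{0,1\}^d$ with $d<t-1$. Suppose that a snapshot for the round just before the trial of $\sigma$ contains strands $S_1,\dots,S_K$ of types $(\sigma,1),\dots,(\sigma,K)$. Then successive refinements through the rounds of this trial lead to a snapshot containing strands of types $(\sigma0,1)$ and $(\sigma1,1)$.
\end{lemma}
\begin{proof}
Blocks of $S_1,\dots,S_K$ can be closed only during the trial of $\sigma$, so their current blocks are open. Round $\nu_d$ has passed, so these blocks have values $x_1,\dots,x_K$, which refinement does not change. By Lemma~\ref{lem:shift}(b), the tuple $(x_1,\dots,x_K)$ fails some test $(i,j,A,A')$. Thus $x_i\in A$ and $x_j\in A'$. Let $(a,b)$ be the index of this test.

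We apply Lemma~\ref{lem:zoom} in every round of the trial. We use
\begin{itemize}
\item SELECT$(S_i)$ in the $a$th address round,
\item SPAWN$(S_i)$ in the $b$th test round,
\item SPAWN$(S_j)$ in the $j$th final round,
\end{itemize}
and SKIP in all other rounds. We must check that the two uses of SPAWN are allowed. Note that an unmarked $\rho$-block inside an open $(\rho-1)$-block is open, so SKIP keeps open current blocks open. Note also that address rounds close nothing.

Among the address rounds, the current block of $S_i$ is marked in the $a$th and in no other. It is still open just before the $b$th test round. Every marked block of that round inside it has address $a$ and value $x_i\in A$, so Rule~2 attaches to it a strand of type $(\sigma0,1)$. Thus SPAWN$(S_i)$ is allowed and adds such a strand.

Now consider $S_j$. Its current block is unmarked in every address round except possibly the $a$th. In the $b$th test round, its new current block therefore has either address $a$ or no address. If this block is unmarked or has no address, then no rule is applied to it. Otherwise Rule~2 is applied with the test $(i,j,A,A')$, and leaves it open because $x_j\in A'$. In all cases the block is open, and the subsequent uses of SKIP keep the current block of $S_j$ open.

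In the $j$th final round, Rule~3 attaches a strand of type $(\sigma1,1)$ to every marked block of that round inside the current block of $S_j$. Thus SPAWN$(S_j)$ is allowed as well. Refinements never discard strands, so the last snapshot contains both new strands.
\end{proof}

\begin{lemma}\label{lem:no}
If $\varphi$ is unsatisfiable, then $\bw(T)\ge B=2^{t-1}K$.
\end{lemma}
\begin{proof}
Suppose that $f$ is a layout of bandwidth at most $B-1$. We show by induction on $d\le t-1$ that, for the round just before stage $d$, there is a snapshot containing a strand of type $(\sigma,1)$ for every $\sigma\in\{0,1\}^d$. For $d=0$, the body of the initial strand has an image of length at least $\ell_0/2$, which gives a $0$-snapshot.

Assume the statement for $d$. In the growth round $(\sigma,i)$, apply SPAWN to a strand of type $(\sigma,i-1)$ in the snapshot. This is allowed by Rule~1, since no block of that strand has been closed yet. In the value round, take any refinement. The snapshot now contains a strand of type $(\sigma,i)$ for all $\sigma\in\{0,1\}^d$ and $i\in[K]$, and so do all its refinements. If $d<t-1$, apply Lemma~\ref{lem:double} to each trial of stage $d$ in turn. This gives the statement for $d+1$.

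After the growth rounds of stage $t-1$, the snapshot contains $2^{t-1}K=B$ strands of distinct types. Their bodies are vertex-disjoint, and their images contain a common interval of positive length. This contradicts Lemma~\ref{lem:density}(c), applied with $B-1$ in place of $B$.
\end{proof}

Lemmas~\ref{lem:size}, \ref{lem:yes} and~\ref{lem:no} together prove the following.

\begin{theorem}\label{thm:reduction}
There is an absolute constant $c_0\ge1$ such that the following holds for all fixed integers $K\ge2$ and $t\ge1$. From a $3$-CNF formula $\varphi$ with $m$ clauses one can construct a tree $T$ of maximum degree at most $3$ with $n\le2^{63tm/K+\cO(\sqrt m)}$ vertices, in time $\cO(n^{c_0})$, such that $\bw(T)\le4tK$ if $\varphi$ is satisfiable, and $\bw(T)\ge2^{t-1}K$ otherwise. The hidden constants depend only on $K$ and $t$.
\end{theorem}

\section{A lower bound for approximating bandwidth}\label{sec:final}

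It remains to choose $K$ and $t$ in terms of $k$ and the approximation ratio.

\begin{theorem}\label{thm:main}
Assume ETH. There is a constant $\delta>0$ such that the following holds for every integer $k\ge1$ and all reals $\alpha\ge2$ and $\gamma\ge1$. If an algorithm with running time $\cO(n^\gamma)$ distinguishes $\bw(T)\le k$ from $\bw(T)>\alpha k$ for $n$-vertex trees $T$ of maximum degree at most $3$, then $\gamma\cdot\log^2\alpha\ge\delta k$.
\end{theorem}
\begin{proof}
Take $\varepsilon$ from Theorem~\ref{thm:eth} and $c_0$ from Theorem~\ref{thm:reduction}, and put
\[
\delta=\min\Bigl\{\frac1{88},\ \frac{\varepsilon}{62000\,c_0}\Bigr\}.
\]
Write $\mu=\log\alpha\ge1$. Suppose that the algorithm exists and that $\gamma\mu^2<\delta k$. Let
\[
t=\lceil2\mu\rceil+8\qquad\text{and}\qquad K=\lfloor k/(4t)\rfloor.
\]
Then $10\le t\le11\mu$ and $k>88\mu\ge8t$. Consequently $K\ge2$ and $4tK\le k<8tK$. Since $t\le2^{t/2}$ and $\alpha\le2^{t/2-4}$, we also have
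\[
\alpha k<8t\alpha K\le2^{t-1}K.
\]
Apply Theorem~\ref{thm:reduction}, with these fixed $K$ and $t$, to a formula with $m$ clauses. The tree has bandwidth at most $k$ if the formula is satisfiable, and more than $\alpha k$ otherwise. So the assumed algorithm decides satisfiability. For all sufficiently large $m$,
\[
\log n\le\frac{64tm}{K}\le\frac{512t^2m}{k}\le\frac{62000\,\mu^2m}{k}.
\]
Building the tree and running the algorithm takes time $\cO(n^{c_0\gamma})$, and
\[
c_0\gamma\log n\le62000\,c_0\,\delta m\le\varepsilon m.
\]
This contradicts Theorem~\ref{thm:eth}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDGRRRS}
M.~B\u{a}doiu, K.~Dhamdhere, A.~Gupta, Y.~Rabinovich, H.~R\"acke, R.~Ravi, and A.~Sidiropoulos.
Approximation algorithms for low-distortion embeddings into low-dimensional spaces.
In \emph{SODA}, 2005.

\bibitem{Bod}
H.~L. Bodlaender.
Parameterized complexity of Bandwidth of caterpillars and Weighted Path Emulation.
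In \emph{WG}, 2021.

\bibitem{BFH}
H.~L. Bodlaender, M.~R. Fellows, and M.~T. Hallett.
Beyond NP-completeness for problems of bounded width: hardness for the W hierarchy.
In \emph{STOC}, 1994.

\bibitem{CFLSS}
T.~Carpenter, F.~V. Fomin, D.~Lokshtanov, S.~Saurabh, and A.~Sidiropoulos.
Algorithms for low-distortion embeddings into arbitrary 1-dimensional spaces.
In \emph{SoCG}, 2018. arXiv:1712.06747.

\bibitem{CLN}
M.~Chudnovsky, D.~Lokshtanov, and E.~Nevo.
Forbidden subgraphs of graphs with low bandwidth.
arXiv:2609.01949, 2026.

\bibitem{CS}
F.~R.~K. Chung and P.~D. Seymour.
Graphs with small bandwidth and cutwidth.
\emph{Discrete Mathematics}, 75, 1989.

\bibitem{DL}
M.~S. Dregi and D.~Lokshtanov.
Parameterized complexity of bandwidth on trees.
In \emph{ICALP}, 2014.

\bibitem{DFU}
C.~Dubey, U.~Feige, and W.~Unger.
Hardness results for approximating the bandwidth.
\emph{J. Comput. Syst. Sci.}, 77(1), 2011.

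\bibitem{DV}
J.~Dunagan and S.~Vempala.
On Euclidean embeddings and bandwidth minimization.
In \emph{RANDOM-APPROX}, 2001.

\bibitem{Feige}
U.~Feige.
Approximating the bandwidth via volume respecting embeddings.
\emph{J. Comput. Syst. Sci.}, 60(3), 2000.

\bibitem{FT}
U.~Feige and K.~Talwar.
Approximating the bandwidth of caterpillars.
\emph{Algorithmica}, 55(1), 2009.

\bibitem{FFLLRS}
M.~Fellows, F.~V. Fomin, D.~Lokshtanov, E.~Losievskaja, F.~Rosamond, and S.~Saurabh.
Distortion is fixed parameter tractable.
\emph{ACM Trans. Comput. Theory}, 5(4), 2013.

\bibitem{IP}
R.~Impagliazzo and R.~Paturi.
On the complexity of $k$-SAT.
\emph{J. Comput. Syst. Sci.}, 62(2), 2001.

\bibitem{IPZ}
R.~Impagliazzo, R.~Paturi, and F.~Zane.
Which problems have strongly exponential complexity?
\emph{J. Comput. Syst. Sci.}, 63(4), 2001.

\bibitem{Monien}
B.~Monien.
The bandwidth minimization problem for caterpillars with hair length 3 is NP-complete.
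\emph{SIAM J. Algebraic Discrete Methods}, 7(4), 1986.

\bibitem{Saxe}
J.~B. Saxe.
Dynamic-programming algorithms for recognizing small-bandwidth graphs in polynomial time.
\emph{SIAM J. Algebraic Discrete Methods}, 1(4), 1980.

\bibitem{Schmidt}
W.~M. Schmidt.
On badly approximable numbers and certain games.
\emph{Trans. Amer. Math. Soc.}, 123, 1966.

\end{thebibliography}

\end{document}
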